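\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\OPT}{{\rm OPT}}
\newcommand{\tw}{{\rm tw}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}

\title{A Polynomial-Time Approximation Scheme for TSP\\
with Disjoint Convex Neighborhoods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n$ pairwise disjoint convex polygons in the plane, consider a shortest
closed curve that meets all of them. We give a deterministic polynomial-time
approximation scheme for finding such a curve. The polygons may have any size
and shape, and may degenerate to segments or points. More generally, they need
only be orthoconvex. This settles the convex case of a question of Mitchell.
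Such schemes were known for fat regions and for parallel segments of similar
length, while for disjoint convex regions the best known ratio was a constant.

The main tool is a new decomposition theorem for planar graphs. If a planar
graph has a Hamiltonian cycle with weighted chords, then deleting chords that
carry an $\eta$-fraction of the weight, and no edge of the cycle, reduces the
treewidth to a function of $\eta$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{region} is a compact connected polygonal subset of the plane with
rational vertices; segments and points are allowed. A \emph{tour} of regions
$R_1,\ldots,R_n$ is a closed curve that meets each of them. The
\emph{traveling salesman problem with neighborhoods} (TSPN) asks for a shortest
tour. We write $\OPT$ for its length, and $|A|$ for the length of a curve or a
plane graph $A$. A polygonal path is \emph{monotone} if both coordinates are
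monotone along it. A region is \emph{orthoconvex} if any two of its points are
joined by a monotone path in the region. Convex regions are orthoconvex, and so
are L-shapes and staircases. Our main result is a polynomial-time approximation
scheme (PTAS).

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, a tour of length at most $(1+\eps)\OPT$ for pairwise
disjoint orthoconvex regions can be computed in deterministic polynomial time.
In particular, this holds for disjoint convex polygons and for disjoint segments.
\end{theorem}

Mitchell~\cite[Section~5]{Mi07} asked whether TSPN has a PTAS for pairwise
disjoint regions. Theorem~\ref{thm:main} answers this for convex regions. It
does not settle the question for arbitrary connected regions. Disjointness
cannot be dropped unless ${\rm P}={\rm NP}$, since TSPN is APX-hard for
intersecting segments~\cite{EFS09}. The exponent of our running time is doubly
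exponential in a power of $1/\eps$.

\paragraph{Deleting chords of a Hamiltonian cycle.}
A weighted planar graph can be brought to bounded treewidth by deleting a light
set of edges~\cite{Ba94}, or by contracting one~\cite{Kl08}. We need a version
in which a prescribed cycle is kept intact. The \emph{chords} of a Hamiltonian
cycle are the edges outside it.

\begin{theorem}\label{thm:chords}
For every $\eta>0$ there is an integer $t(\eta)$ with the following property.
Let $J$ be a planar graph with a Hamiltonian cycle whose chords have nonnegative
weights. Then there is a set of chords, with at most an $\eta$-fraction of the
total weight, whose deletion leaves a graph of treewidth at most $t(\eta)$.
\end{theorem}

\paragraph{Improving a given tour.}
Theorem~\ref{thm:main} follows from two statements. The first one locates an
optimal tour; it is a variant of an observation in~\cite{Mi07}. We assume
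$n\geq3$ throughout.

\begin{proposition}\label{pro:locate}
Pairwise disjoint regions have an optimal tour that lies within distance
$10\Delta$ of a vertex of some region, where $\Delta$ is the diameter of the tour.
\end{proposition}

\begin{theorem}\label{thm:improve}
Let pairwise disjoint orthoconvex regions lie in an axis-parallel square of side
$L$, and suppose that some optimal tour has diameter at least $L/40$. For fixed
$\eps>0$, given a tour $A$, one can compute a tour of length at most
$\OPT+\eps|A|$ in deterministic polynomial time.
\end{theorem}

The obstacle to dynamic programming for TSPN is that a subproblem must know
which regions it has to visit, and many long regions can cross its boundary. We
use $A$ to list the regions in a linear order. We then show that a near-optimal
solution, together with its incidences to the regions and \emph{the path formed
by the list}, has bounded treewidth. The regions of each subproblem therefore
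form a bounded number of intervals of the list. Neither the list nor the tour
may be broken, which is why Theorem~\ref{thm:chords} is needed.

\paragraph{Related Previous Work.}
TSPN was introduced by Arkin and Hassin~\cite{AH94}. For points there is a
PTAS~\cite{Ar98,Mi99}. Connected regions admit an
$O(\log n)$-approximation~\cite{MM95}, and disjoint connected regions a
constant-factor approximation~\cite{Mi10}. Approximation schemes for
neighborhoods are known in the following settings.
(1)~Disjoint fat regions were treated by Mitchell~\cite{Mi07} (see also
Spirkl~\cite{Sp13}), and fat weakly disjoint regions in doubling metrics by Chan
and Jiang~\cite{CJ18}.
(2)~Ghaseminia and Salavatipour~\cite{GS25} gave a PTAS for parallel segments
whose lengths differ by a bounded factor.
(3)~Bateni et al.~\cite{BDHM16} gave a PTAS for group Steiner tree in planar
graphs when each group lies on a face.

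Several ingredients below come from earlier work. Repeated improvement of a
given solution is the bootstrapping of~\cite{BDHM16}. Describing subproblems by
intervals of a known tour is an idea of Klein and Marx~\cite{KM14}. Our quadtree
is shifted as in~\cite{Ar98} and graded by a local feature size as in mesh
generation~\cite{Ru95}. Weighted hitting sets were applied to TSPN
in~\cite{DT15}. Ours are obtained by the sampling method of Clarkson and
Shor~\cite{CS89}, in the spirit of~\cite{Va10}. The columns in
Section~\ref{sec:chords} are modeled on Rokhlin towers for interval exchanges.

\paragraph{Motivation.}
A natural way to handle a troublesome region is to walk around it. Dumitrescu
and T\'oth~\cite{DT14} determined how costly this can be. They showed that $n$
disjoint homothets of a convex body, all touching the boundary of a convex
container, can have total perimeter $\Theta(\log n)$ times that of the
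container, although this boundary is itself a tour. For thin bodies of varying
shape the loss can be much larger. Our argument therefore pays only for the
perimeters of certain auxiliary squares, and these add up to $O(|A|)$.

\section{Preliminaries}\label{sec:prelim}

\begin{proof}[Proof of Proposition~\ref{pro:locate}]
Take an optimal tour and a disk of radius $9\Delta$ centered on it. We are done
if the disk contains a vertex. Otherwise the tour meets an edge $e_i$ of each
$R_i$, and these edges cross the disk in disjoint chords within distance
$\Delta$ of the center. Each chord cuts off two arcs of angle more than
$2\pi/3$, so among any three chords one separates the other two. Hence there are
two extreme chords, on edges $e$ and $e'$, separated by all the others.

A segment joining points of the tour on $e$ and $e'$ meets every $e_i$ and has
length at most $\OPT/2$. Slide it parallel to itself, with its ends on $e$ and
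$e'$, in a direction in which it does not get longer. It meets every $e_i$ until
it first contains an endpoint of one of them. At that moment the doubled segment
is an optimal tour through a vertex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:improve}]
Guess the vertex in Proposition~\ref{pro:locate} and a power of two $L$ with
$20\Delta\leq L<40\Delta$. There are polynomially many choices. Intersect the
regions with the axis-parallel square of side $L$ centered at the vertex. This
preserves orthoconvexity and, for the right guess, $\OPT$. Joining one point of
each region gives a tour of length $O(n\,\OPT)$. Apply
Theorem~\ref{thm:improve} $O(\log(n/\eps))$ times, each time shortcutting to one
vertex per region. The final length is $(1+O(\eps))\OPT$.
\end{proof}

We use the following standard fact about the treewidth $\tw$.

\begin{lemma}\label{lem:congestion}
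Suppose that the vertices of a graph $G'$ are mapped to connected subgraphs of
$G$, so that the images of adjacent vertices intersect or are joined by an edge.
If each vertex of $G$ lies in at most $c$ images, then $\tw(G')<c(\tw(G)+1)$.
\end{lemma}
\begin{proof}
In a tree decomposition of $G$, replace each bag by the set of vertices of $G'$
whose images meet it.
\end{proof}

\paragraph{Slitting a tree.}
Let $G$ be a plane graph with a spanning tree $T$, and let $X$ be a set of
edges. Define a graph $G_X$ as follows. Delete the edges of $X\setminus T$.
Replace each component $Y$ of the forest $(V(G),X\cap T)$, single vertices
included, by the boundary cycle $C_Y$ of a thin neighborhood of $Y$. This cycle
has a vertex for each end of a remaining edge at $Y$, and the edge now ends
there. It also has a \emph{corner} vertex for each angle of $G$ at a vertex of
$Y$.

Every vertex of $G_X$ stands for a vertex of $G$ and inherits its position, so
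$|C_Y|=2|Y|$. The walk around $T$ becomes a closed walk in $G_X$ that visits
each corner once and each vertex at most twice.

\begin{lemma}\label{lem:slit}
If the edges of $G$ have nonnegative weights, then some set $X$ with at most an
$\eta$-fraction of the weight satisfies $\tw(G_X)\leq 2t(\eta)+1$.
\end{lemma}
\begin{proof}
Take the boundary cycle of a thin neighborhood of $T$, with a vertex at each
corner. The edges outside $T$ are outer chords. Add an inner chord across each
edge of $T$, with the weight of that edge. Let $X$ correspond to the chords
deleted by Theorem~\ref{thm:chords}. The remaining inner chords divide the
inside of the cycle into faces, one for each $Y$. Contracting the inner chords
on the boundary of this face gives $C_Y$. Map both ends of each remaining tree
edge to its inner chord, and every other vertex of $G_X$ to itself.
Lemma~\ref{lem:congestion} applies with $c=2$.
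\end{proof}

\paragraph{Traces of disjoint paths.}
Let $\cU$ be a finite set of squares with disjoint interiors. Write $s(Q)$ for
the side of a square $Q$, and $s(\cU)$ for the sum of the sides. Fix pairwise
disjoint simple paths in general position with respect to the squares. The
\emph{trace} of a subpath is the set of squares of $\cU$ that it meets.

\begin{lemma}\label{lem:traces}
For $K\geq2$, the sum of $\min_{Q\in S}s(Q)$ over all distinct nonempty traces
$S$ of size at most $K$ is $O(K^4)\,s(\cU)$.
\end{lemma}
\begin{proof}
For $\cS\subseteq\cU$, join two squares of $\cS$ if some subpath meets them and
no other square of $\cS$. Minimal such subpaths do not cross, so this graph is
planar. In particular, no five squares are shattered by the traces. By the
Sauer--Shelah lemma~\cite{Sa72}, the traces cut out $O(m^4)$ subsets from any
$m$ squares.

Call two squares \emph{close} if they lie in a common trace of size at most $K$.
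Sample the squares of $\cS$ independently with probability $1/K$. A close pair
in $\cS$ is an edge of the planar graph of the sample with probability
$\Omega(K^{-2})$. Hence $\cS$ contains $O(K|\cS|)$ close pairs. Some square of
$\cS$ is therefore close to only $O(K)$ others in $\cS$, and lies in $O(K^4)$
traces of size at most $K$ contained in $\cS$. By induction, $\cS$ contains
$O(K^4|\cS|)$ such traces. Apply this to $\cS=\{Q:s(Q)\geq x\}$ and integrate
over $x>0$.
\end{proof}

\section{Deleting Chords: Proof of Theorem~\ref{thm:chords}}\label{sec:chords}

By splitting vertices, we may assume that no two chords share an end. Drop one
edge of the cycle, which changes the treewidth by at most one, and lay the
remaining path along the real line. The chords fall into two \emph{pages}. The
\emph{span} of a chord is the interval between its ends, and two spans on the
same page are disjoint or nested. We may assume that the weights are positive
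and sum to $1$. We fix an integer $k\geq2$ and delete weight $O(1/k)$. Constants
$D,H,f,g,N$, depending only on $k$, will be chosen in this order.

We partition the line more and more finely. Each part will be a union of
boundedly many intervals, and no surviving chord will join two parts.

\subsection{Stacks and Bands}

The chords of a page form a forest under nesting. Repeatedly remove a heaviest
root-to-leaf path from this forest, and call each removed path a \emph{stack}.

To avoid coincidences, replace each vertex by a short interval, and each chord
by a continuum of nested copies that share its weight uniformly. Until the last
paragraph of this section, a \emph{chord} means one of these copies. Finite sets
of chords have weight zero and are ignored.

For a stack $P$, let $w(P)$ be its weight and $J_P$ the open interval spanned by
its chords. By the greedy choice,
\begin{equation}\label{eq:stack}
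\text{a nested family of chords inside $J_P$, on the page of $P$, has weight at most $w(P)$.}
\end{equation}
Choose a continuous decreasing involution $\varphi_P$ of $J_P$ that exchanges
the ends of each chord of $P$. The three \emph{seeds} of $P$ are the ends of
$J_P$ and the fixed point of $\varphi_P$. A stack $P'$ is \emph{nested in} $P$
if it is on the same page and $J_{P'}\subsetneq J_P$. Then $w(P')\leq w(P)$, and
$J_{P'}$ contains neither the fixed point nor an end of a chord of $P$.

Delete the stacks for which $\lfloor\log_g w(P)\rfloor$ has a given residue
modulo $k$, choosing the residue so that the loss is at most $1/k$. The other
stacks fall into \emph{classes} $1,2,\ldots$, with numbers $\omega_b$ such that
\begin{equation}\label{eq:classes}
\omega_b\leq w(P)\leq g^k\omega_b\ \text{ in class $b$},\qquad
w(P)\leq\omega_b/g\ \text{ in all later classes}.
\end{equation}

Let $P$ have class at most $b$. A pair $\{x,\varphi_P(x)\}$ of distinct points
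is \emph{$b$-valid} if neither point lies in $J_{P'}$ for any stack $P'$ of
class at most $b$ nested in $P$. All chords of classes at most $b$ are
$b$-valid. Each point lies in at most one $b$-valid pair on each page. Thus the
$b$-valid pairs form a graph of maximum degree two on $\RR$, and we call its
components \emph{$b$-trails}. These definitions are not affected by any later
deletion of chords.

A \emph{band} is the set of pairs $\{x,\varphi_P(x)\}$, where $x$ ranges over an
open interval on one side of the fixed point. It joins two intervals by a
decreasing bijection, and it has the page and the class of $P$. It
\emph{carries} the surviving chords among its pairs, and its weight is their
weight. Deleting a band deletes these chords.

\subsection{Chains and Columns}

An \emph{open chain} of length $m$ consists of disjoint open intervals
$I_1,\ldots,I_m$ and, for each $j<m$, a band joining a subinterval of $I_j$ to a
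subinterval of $I_{j+1}$. A \emph{closed chain} has an additional \emph{closing
band} between subintervals of $I_m$ and $I_1$. In both cases, two bands at the
same interval must be on different pages. A chain is a \emph{column} if, for
each $j<m$, the band joins all of $I_j$ to all of $I_{j+1}$.

Give each interval of a chain a real coordinate, so that all bands except the
closing one preserve the coordinate. A closed chain has even length, so its
closing band is increasing in these coordinates. Extend it to an increasing
homeomorphism $\psi$ of $\RR$.

We \emph{prepare} a closed chain as follows. In each component of
$\{x:\psi(x)\neq x\}$ choose a point $y$. For a residue $r$, let the
\emph{breakpoints} be the points $\psi^{r+kj}(y)$, $j\in\mathbb Z$, together
with the fixed points of $\psi$. Delete each chord of the closing band that has
a breakpoint strictly between the coordinates of its ends. A chord is deleted
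for at most one residue modulo $k$, so the best $r$ costs at most $1/k$ of the
weight of this band. The breakpoints form a closed set, and each complementary
interval has endpoints of the form $u$ and $\psi^k(u)$.

\begin{lemma}\label{lem:cut}
Consider an open chain or a prepared closed chain of length $m$, with $z$ marked
points. By cutting its intervals at $(km)^{O(1)}(z+1)$ points, including the
marked ones, we can divide it into columns with the following properties.
\begin{itemize}\itemsep 0pt
\item[\rm(a)] Every chord carried by the chain is carried by a column.
\item[\rm(b)] The bands of a column are restrictions of consecutive bands of the
chain, going at most $k$ times around if the chain is closed. A closed column
goes around once. It inherits the closing band and the breakpoints, and so it is
prepared.
\item[\rm(c)] The division can be reached by repeatedly splitting a set in two,
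with every set a union of at most $km$ intervals.
\end{itemize}
\end{lemma}
\begin{proof}
Call a coordinate \emph{special} if it belongs to a marked point, to an end of
an interval, or to an end of one of the two subintervals joined by a band. There
are $O(z+m)$ special coordinates.

If the chain is open, cut all intervals at the special coordinates, from left to
right. In each resulting slice, every interval and every band is either full or
absent. So the slice falls into open columns.

If the chain is closed, cut all intervals at the nearest breakpoints on both
sides of each special coordinate, or at the coordinate itself if it is a
breakpoint. Restrict the closing band to the pairs that stay in one slice. No
surviving chord is lost. If a slice still contains a special coordinate, then it
lies between some $u$ and $\psi^k(u)$. Cutting it at
$\psi(u),\ldots,\psi^{k-1}(u)$ unrolls it into open chains with at most $km$
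intervals in total. Any other slice is a closed column or, if an interval or a
band is absent, a union of open chains. Apply the open case to all these open
chains.
\end{proof}

\subsection{Refining the Partition}

Set $D=2k\lceil\ln 2k\rceil$. \emph{Ban} each class independently with
probability $1/k$, and delete the chords of the banned classes. Their stacks
still count in the definitions of seeds and valid pairs.

Start with one column, consisting of a single interval that contains all chord
ends and seeds. Stage $b$ handles class $b$. After it, this interval minus
finitely many cut points is partitioned into columns, and the following
invariants hold.
\begin{itemize}\itemsep 0pt
\item[(I1)] No interval contains a seed of class at most $b$. All closed columns
are prepared. All bands have unbanned classes, at most $b$.
\item[(I2)] Every surviving chord of class at most $b$ is carried by a column.
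Every other surviving chord has both ends in one interval.
\item[(I3)] The bands of a column have at most $D$ distinct classes. For each
$c$, a run of consecutive bands of classes at most $c$ contains at most $k^2$
bands of class $c$. In a closed column the closing band has the largest class,
and at most $k$ bands have that class.
\end{itemize}
By induction on $d$, a run with $d$ distinct classes has at most $(k^2+1)^d-1$
bands. Hence every column has length at most $H=(k^2+1)^D$. Invariant (I3) is
preserved by Lemma~\ref{lem:cut}(b), and also when bands are removed. Stage $b$
has four steps.

\paragraph{Step 1: separating the seeds.}
In each interval, mark every $N$th seed of class $b$. Apply Lemma~\ref{lem:cut}
to each column that has a mark. Delete all chords of class at least $b$ that
span a new cut point. Now every column contains at most $HN$ seeds of class $b$.

Columns without such seeds are left alone. The next three steps are carried out
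separately inside each column with $z\geq1$ seeds.

\paragraph{Step 2: making room for the new bands.}
The \emph{new bands} are the maximal bands of class $b$ whose pairs are
$b$-valid and which lie, with both ends, in a single interval of the column. If
class $b$ is banned, we take no new bands. The new bands carry all surviving
chords of class $b$ in the column. There are $O(z)$ of them, because the
innermost limit pair of a new band contains a seed in the column: either the
fixed point of its stack, or an end of the span of a stack nested directly in it.

Mark the seeds and the four ends of each new band, and apply
Lemma~\ref{lem:cut} to the column with its old bands. No interval now contains a
seed of class at most $b$. So in each old band either all pairs are $b$-valid or
none is. Remove the bands of the second kind, which carry no chords. Apply
Lemma~\ref{lem:cut} to the open chains that arise, to obtain columns again.

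A \emph{side} is an interval together with a page. It is \emph{free} if no old
band uses it. An open column has two free sides, and a closed column has none.
Since all old and new bands are now valid, the new bands meet only free sides.

\paragraph{Step 3: inserting the new bands.}
Split the new bands at all cut points into \emph{pieces}, each joining
subintervals of two free sides. Let $q\leq(kH)^{O(1)}z$ be the number of pieces,
and $w$ their total weight. If $w=0$, delete them all. Otherwise put
$\tau=w/(kq)$ and repeat the following move while some free side meets two or
more pieces. Choose a point of that side between two pieces, and cut its column
at this coordinate. The cut splits at most one piece, at the other free side of
the column. If one of the two parts has weight at most $\tau$, delete that part.

Define the \emph{excess} as the sum, over all sides that meet a piece, of the
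number of their pieces minus one. It starts at no more than $2q$. A move reduces
it by one at the chosen side. The move can increase it only by one, at the far
end of the split piece, and only if both parts are kept. So at most $2q$ moves
delete a part or split nothing, and they delete weight at most $2q\tau=2w/k$.
Each of these moves reduces the number of pieces heavier than $\tau$ by at most
one. Every other move increases this number, which never exceeds $kq$. Hence
there are $O(kq)$ moves.

Now each free side meets at most one piece, so the pieces link the open columns
into open and closed chains. From each chain with more than $k$ pieces, delete
evenly spaced pieces so that all remaining chains have at most $k$ pieces. With
the best offset, this costs at most $2w/k$. In each new closed chain, choose a
piece as the closing band and prepare the chain, at total cost at most $w/k$.
Divide all new chains into columns by Lemma~\ref{lem:cut}. These columns satisfy
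(I3), except possibly for the bound $D$.

\paragraph{Step 4: limiting the number of classes.}
From each column with more than $D$ classes, delete all bands of class $b$. It
falls into open columns, each of which is part of an old one. Finally, delete
all chords of classes later than $b$ that span a cut point made in Steps 2--3.
All invariants now hold.

\paragraph{The deleted weight.}
There is $f=(kH)^{O(1)}$, independent of $g$ and $N$, such that Step 1 makes at
most $f$ cuts per mark, and Steps 2--3 make at most $f$ cuts per seed. Put
$g=kf$ and $N=kfg^k$. Suppose that class $b$ has $n_b$ stacks, of total weight
$w_b\geq n_b\omega_b$. By~\eqref{eq:stack} and~\eqref{eq:classes}, the chords
deleted in stage $b$ for spanning a cut point have weight at most
\[
\frac{3n_b}{N}\cdot f\cdot 2g^k\omega_b+3n_b\cdot f\cdot\frac{2\omega_b}{g}
\leq\frac{12w_b}{k}.
\]
Step 3 deletes at most $5w_b/k$. The bans delete $1/k$ in expectation.

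Suppose that a chord $e$ of class $b$ is deleted with its band in Step 4. All
bands of its column are $b$-valid. They join full intervals, except possibly a
closing band, which has class $b$. So the $b$-trail of $e$ has a connected part
that contains $e$ and more than $D$ classes, none of them banned. Thus in one of
the two directions from $e$, the first $D/2$ distinct classes on the trail are
all unbanned. The trail does not depend on the bans, so this has probability at
most $2(1-1/k)^{D/2}\leq1/k$.

Altogether the expected loss is $O(1/k)$. Fix bans for which this bound holds.

\paragraph{The treewidth.}
After the last stage, apply Lemma~\ref{lem:cut} once more, with a mark between
any two consecutive short intervals that replaced the vertices. Keep an original
chord if its surviving copies have positive weight, and represent it by one
surviving copy that avoids all cut points. Represent each remaining vertex by a
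point of its short interval that is not a cut point. The original chords not
kept have weight $O(1/k)$.

All our refinements can be written as successive splits of a set in two, where
every set is a union of at most $t_0=kH+fHN$ intervals. For Step 1 and the final
cuts this is Lemma~\ref{lem:cut}(c). For Steps 2--4 it holds because they make
at most $fHN$ cuts in one column. By (I2), no split separates the ends of a kept
chord. So at most $2t_0$ edges leave any of these sets, and each final set
contains at most $H$ vertices. Give each set the bag consisting of the ends of
the edges that leave it or its children, and add its own vertices if it is
final. This is a tree decomposition of width $O(t_0)$. Taking $k$ to be a large
multiple of $1/\eta$ proves the theorem. \qed

\section{Improving a Tour: Proof of Theorem~\ref{thm:improve}}\label{sec:improve}

Put $W=|A|$, so that $W\geq\OPT\geq L/20$. It suffices to find a tour of length
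$\OPT+O(\eps W)$. Constants in $O(\cdot)$ are absolute, while those in
$O_\eps(\cdot)$ may depend on $\eps$.

Adding a tiny axis-parallel square to every region, as a Minkowski sum,
preserves disjointness and orthoconvexity and changes tour lengths negligibly.
We may therefore choose all points and paths in the regions in general position.

\subsection{Cells and Certificates}

Let $c_i\in R_i$ be a vertex of $A$. Put $\lambda=\eps L/n$, and let $d_i$ be
$\lambda$ plus half the perimeter of the axis-parallel bounding box of $R_i$.
Scan the regions by increasing $d_i$. Make $R_i$ a \emph{leader} if the disk of
radius $2d_i$ about $c_i$ is disjoint from the corresponding disks of the
previous leaders. Define
\[
\rho(x)=\min\{|x-c_i|+d_i:\ R_i\text{ is a leader}\}.
\]
This function is $1$-Lipschitz and at least $\lambda$. We have
$\rho(c_j)\leq5d_j$ for every $j$, and $d_i\leq\rho\leq2d_i$ on every leader $R_i$.

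Let $\delta$ be the largest number of the form $L/2^j$ not exceeding
$\lambda/3000$. Take a square of side $2L$ containing the given square, with the
lower left corners offset by a vector in $(\delta\mathbb Z\cap[0,L))^2$. The
algorithm tries all these \emph{shifts}. Subdivide the square as a quadtree,
splitting a square while its side exceeds $1/1000$ of the value of $\rho$ at its
center. The leaves, taken as closed squares, are the \emph{cells}. If $3Q$ is
the concentric square with three times the side of a cell $Q$, then
\begin{equation}\label{eq:cells}
\rho(x)/3000\leq s(Q)\leq\rho(x)/900\qquad\text{for all }x\in3Q.
\end{equation}
This has the following consequences.
\begin{itemize}\itemsep 0pt
\item[(C1)] There are $O(n^2/\eps^2)$ cells, each of diameter less than $L/100$.
Each has $O(1)$ neighbors, and each point lies in $O(1)$ squares $3Q$.
\item[(C2)] The cells met by a curve of length $\ell$ that meets a cell $Q_0$
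have total side $O(\ell+s(Q_0))$. Indeed, either the curve has length at least
$s(Q)$ in $3Q$ for every cell $Q$ that it meets, or it stays in one such square
and meets $O(1)$ cells of comparable sides.
\item[(C3)] A leader $R_i$ meets $O(1)$ cells, all of side $\Theta(d_i)$. The
points $c_i$ of distinct leaders lie in distinct cells. By (C2), the sum of
$d_i$ over all leaders is $O(W)$.
\item[(C4)] A curve that meets all leaders comes within distance $O(s(Q))$ of
every cell $Q$.
\end{itemize}

If a region $R_j$ other than a leader lies in one cell, then $d_j\leq2\lambda$
by~\eqref{eq:cells}. It is then within distance $O(\lambda)$ of every point of
some leader. We set all such regions aside, since they can be visited at the end
at total cost $O(\eps L)$. The remaining regions other than leaders are
\emph{ordinary}.

\paragraph{The list.}
The boundaries of the cells met by $A$ form a connected plane graph. Each
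ordinary region meets it; choose a common point, interior to an edge, as the
\emph{anchor} of the region. The anchor of a leader $R_i$ is $c_i$. Join $c_i$
to the boundary of its cell by a horizontal segment, called a \emph{spur}. Turn
the resulting graph into a tree $T_0$ by slightly shortening some cell edges at
one end, without losing an anchor or the foot of a spur. By (C2), $|T_0|=O(W)$.
List the regions in the order in which a walk around $T_0$, starting at a corner
of a cell, first reaches their anchors.

\paragraph{Definition of a certificate.}
A \emph{certificate} consists of
\begin{itemize}\itemsep 0pt
\item a connected multigraph $M$ with even degrees, whose vertices are placed at
points of the quadtree square;
\item a multiset of \emph{paid cells};
\item an assignment of each listed region to a vertex of $M$ lying in it or, for
ordinary regions only, to a paid cell that meets it.
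\end{itemize}
An Euler tour of $M$ visits all leaders. By (C4), we can extend it around a paid
cell $Q$ at cost at most $\kappa\,s(Q)$, for an absolute constant $\kappa$. This
visits every ordinary region that meets $Q$. So a certificate yields a tour of
the listed regions whose length is at most its \emph{cost}, defined as
$|M|+\kappa\sum s(Q)$, summed over the paid cells.

Form a graph from $M$ by adding a vertex for each paid cell and each listed
region. Add an edge for each assignment, and an edge between any two consecutive
regions of the list. The \emph{width} of the certificate is the treewidth of
this graph, and its \emph{size} is the number of vertices and edges.

\begin{lemma}\label{lem:dp}
Fix $t$ and $\eps$. If there is a certificate of width at most $t$, size at most
$\nu$ and cost $c$, then a tour of length at most $c+O(\eps L)$ can be computed
in time polynomial in $\nu$ and the input size.
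\end{lemma}
\begin{proof}
Round the vertices of $M$ to a grid of spacing $\eps L/\nu$, and allow a region
to be assigned to a point or a cell within this distance. The rounding and the
final detours cost $O(\eps L)$.

Build the certificate along a tree decomposition. The operations are to
introduce a vertex, to add an edge inside the bag, to forget a vertex, and to
join two partial solutions with the same bag. A state records:
\begin{itemize}\itemsep 0pt
\item the at most $t+1$ vertices of the bag, each a grid point, a cell or a
region, and which of these regions are already assigned;
\item the degree parities and the connectivity of the vertices of $M$ in the
bag, and whether a component of $M$ has been completed;
\item the set of forgotten regions.
\end{itemize}
A region may be forgotten only when it is assigned, and a vertex of $M$ only
when its degree is even. A cell is paid for when it is forgotten. Only one
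component of $M$ may be completed.

If exactly one of two consecutive regions has been forgotten, then the other is
in the bag. So it suffices to consider states whose forgotten regions form at
most $t+2$ intervals of the list. There are polynomially many such states. For
each of them, compute the least cost attainable with $j$ operations, for
$j=1,\ldots,O(t\nu)$. A state with an empty bag and all regions forgotten gives
the tour.
\end{proof}

It remains to prove the following. Its proof is not part of the algorithm.

\begin{lemma}\label{lem:structure}
For some shift, there is a certificate of cost $\OPT+O(\eps W)$, width
$O_\eps(1)$ and size $(n/\eps)^{O(1)}$.
\end{lemma}

\subsection{Links and Bundles}

Choose points $p_i\in R_i$ in general position, close to the points where an
optimal tour visits the regions. Let $\pi$ be a shortest tour through them. It
is a simple polygon of length at most $\OPT+\eps L$, and by (C1) it does not lie
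in one cell. For each listed region choose a monotone path $\sigma_i\subseteq
R_i$ from its anchor to $p_i$. These paths are pairwise disjoint.

The polygon $\pi$ crosses the lines of the $\delta$-grid $O(|\pi|/\delta+n)$
times. By~\eqref{eq:cells}, a given crossing can lie on the boundary of a cell
of side $s$ for only $O(1)$ values of $s$. For each value, this has probability
at most $\delta/s$ under a random shift. So we can fix a shift with
\[
\sum_Q s(Q)\cdot\#(\pi\cap\partial Q)=O(W).
\]
Call a cell \emph{crowded} if $\pi$ crosses its boundary more than $1/\eps$
times. The crowded cells have total side $O(\eps W)$.

Let $\cU_0$ be the set of cells that meet $A$, $\pi$, or a leader. Their union
is connected, and $s(\cU_0)=O(W)$. Choose $K=O_\eps(1)$ with $K\geq2$ and
$K^4(1-\eps)^K\leq\eps$. Sample each cell of $\cU_0$ with probability $\eps$.
Consider the traces of subpaths of the $\sigma_i$ on $\cU_0$, and add the
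smallest cell of every trace of size exactly $K$ that the sample misses. By
Lemma~\ref{lem:traces}, some outcome has total side $O(\eps W)$.

Add the crowded cells to this outcome. Then, for each cell chosen so far, add
the cells met by a shortest segment from it to $\pi$. Let $\cB$ be the resulting
set, and $\partial\cB$ the union of the boundaries of its cells. By (C2) and
(C4), $s(\cB)=O(\eps W)$. The set
\[
\pi^+=\pi\cup\partial\cB
\]
is connected. Put $\cU=\cU_0\cup\cB$.

The \emph{link} of a region is the initial part of $\sigma_i$ up to its first
point on $\pi^+$, which we call its \emph{contact}. A link is \emph{trivial} if
it is a single point. An \emph{ordinary link} is a nontrivial link of an
ordinary region. It starts on a cell boundary, so it avoids the cells of $\cB$
except at its contact. Hence its trace on $\cU$ has at most $K$ cells.

Let $\Gamma$ be the connected plane graph formed by $\pi$ and the boundaries of
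the cells of $\cU$. Its vertices are the corners of cells that lie on it and the
crossings of $\pi$ with cell boundaries. We have $|\Gamma|=O(W)$. The
\emph{itinerary} of an ordinary link is the sequence of edges of $\Gamma$ that
it meets, together with the sides on which it arrives and leaves. A monotone
path meets each cell in a connected set. So an itinerary has $O(K)$ edges, and
no edge occurs twice in it.

A \emph{bundle} is the set of all ordinary links with a given itinerary. The
links of a bundle $\beta$ have the same trace; let $Q_\beta$ be its smallest
cell. The \emph{range} of $\beta$ on an edge of its itinerary is the smallest
subarc containing the points where its links meet this edge.

\begin{lemma}\label{lem:bundles}
We have $\sum_\beta s(Q_\beta)=O_\eps(W)$. The links of a bundle meet all edges
of their itinerary in the same order, up to reversal. Each point of $\Gamma$
lies in the ranges of $O(K^2)$ bundles.
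\end{lemma}
\begin{proof}
Each edge of an itinerary lies in a cell that is not crowded and that belongs to
the trace or is adjacent to it. Such a cell contains $O(1/\eps)$ edges of
$\Gamma$. So $O_\eps(1)$ bundles have any given trace, and
Lemma~\ref{lem:traces} gives the first claim.

Since $\Gamma$ is connected, its faces on the sphere are disks. Between two
consecutive edges of its itinerary, a link crosses a face from one edge to a
different edge. Two links of a bundle cut a quadrilateral out of this face. Any
link that enters the quadrilateral between them must reach the other edge
between them, because links are disjoint and do not meet an edge twice. This
proves the second claim.

If the ranges of two bundles on an edge $e$ intersect, then a link of one bundle
meets $e$ between two links of the other. On each side of $e$, it stays between
them until it ends or they end. So, of the two itineraries read from $e$ on that
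side, one is a prefix of the other. Now consider all bundles whose ranges
contain a given point of $e$. On each side of $e$, their itineraries are
prefixes of a single sequence of length $O(K)$. Each of these bundles is
determined by two prefix lengths and a direction.
\end{proof}

The order in Lemma~\ref{lem:bundles} gives each link at most two
\emph{neighbors} in its bundle. Define the \emph{price} $\mu(\ell)$ of a link
$\ell\in\beta$ as $s(Q_\beta)/\#\beta$ plus the distances from its contact to
the contacts of its neighbors. The price of the link of a leader $R_i$ is its
length, which is at most $d_i$. The distances between consecutive contacts of a
bundle add up to at most the length of its range on its last edge. By
Lemma~\ref{lem:bundles} and (C3),
\begin{equation}\label{eq:prices}
\sum_\ell\mu(\ell)=O_\eps(W).
\end{equation}

\subsection{A Certificate of Bounded Width: Proof of Lemma~\ref{lem:structure}}

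Let $G_0$ be the plane graph formed by $T_0$, $\pi^+$ and the links of the
leaders. It is connected, and $|G_0|=O(W)$. Let $G$ be obtained by adding the
ordinary links. Both graphs are subdivided at all anchors, contacts and
crossings, so they have the same vertices. Extend $T_0$ to a spanning tree $T$
of $G_0$.

The edges of $G_0$ outside $T$ form a spanning tree of the dual of $G_0$. Root
this dual tree at the outer face. For each of its edges $e$, let $F_e$ be the
incident face farther from the root. These faces are distinct, so their boundary
walks have total length at most $2|G_0|$.

An edge of $G$ \emph{threatens} a link if it is incident to a vertex of the link
other than the contact. A monotone path crosses each spur and each cell edge at
most once. Hence each link is threatened by $O(K)$ edges. Define
\[
w(e)=\sum_{\ell\text{ threatened by }e}\mu(\ell)\ +\
\begin{cases}
|e| & \text{if } e\in T,\\
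|\partial F_e| & \text{if } e\in G_0\setminus T,\\
0 & \text{otherwise.}
\end{cases}
\]
By~\eqref{eq:prices}, the total weight is $O_\eps(W)$. Lemma~\ref{lem:slit},
with $\eta$ small enough in terms of $\eps$, gives a set $X$ such that
\[
w(X)\leq\eps W\qquad\text{and}\qquad\tw(G_X)=O_\eps(1).
\]
A nontrivial link is \emph{damaged} if an edge of $X$ threatens it, and
\emph{intact} otherwise. The damaged links have total price at most $\eps W$.

\paragraph{The multigraph.}
Let $Z$ be the subgraph of $G_0$ with all its vertices and with the edges of
$\partial\cB$, of $X\cap T$, of the damaged links of leaders, and of
$\partial F_e$ for all $e\in X\cap(G_0\setminus T)$. Then $|Z|=O(\eps W)$, and
$Z$ contains every edge of $X$ that lies in $G_0$. Let $Z^\circ$ be the subgraph
of $G_X$ formed by all cycles $C_Y$ and the edges of $Z\setminus X$. Its length
is at most $2|Z|$.

We claim that, for every edge $e$ of $Z$, the cycles representing its two ends
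lie in one component of $Z^\circ$. This is clear unless $e\in X\setminus T$. In
that case the rest of $\partial F_e$ is a walk in $Z$ between the ends of $e$.
Its edges are in $T$ or lie deeper than $e$ in the dual tree, so the claim
follows by induction from the leaves. Thus the components of $Z^\circ$
correspond to those of $Z$.

Let $M$ consist of the edges of $\pi$ outside $Z$, together with the components
of $Z^\circ$ whose counterparts in $Z$ meet $\pi$. Then $M$ is connected. Since
$\pi$ is closed, each of these components contains an even number of ends of
edges of $\pi\setminus Z$. It therefore contains an even number of vertices of
odd degree in $M$, and doubling some of its edges makes all degrees even. Now
\[
|M|\leq|\pi|+4|Z|=\OPT+O(\eps W).
\]
Since $\pi^+$ is connected and $\partial\cB\subseteq Z$, the cycle representing
any contact is contained in $M$.

\paragraph{The assignment.}
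Let $\Omega$ be the walk around $T$, viewed in $G_X$ and started at the same
place as the walk around $T_0$. Let $v_i$ be the first corner on $\Omega$ that
stands for the anchor of $R_i$. Since $T_0\subseteq T$, the corners $v_i$ occur
in the order of the list. There are four cases.
\begin{itemize}\itemsep 0pt
\item[(i)] The link of $R_i$ is intact. Assign $R_i$ to the vertex of $M$ where
the link ends.
\item[(ii)] The link is trivial, or it is the damaged link of a leader. Then the
anchor and the contact lie in one component of $Z$, so $v_i\in M$. Assign $R_i$
to $v_i$.
\item[(iii)] The link belongs to a bundle $\beta$ all of whose links are
damaged. Pay for one copy of $Q_\beta$, and assign all regions of $\beta$ to it.
\item[(iv)] The link is damaged, but its bundle has an intact link. Fix one
intact link in the bundle, and let the \emph{parent} of a damaged link be its
neighbor in the direction of this one. Add to $M$ a new vertex at the contact of
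the damaged link, and assign $R_i$ to it. Join it by a doubled edge to the
vertex assigned to the region of its parent.
\end{itemize}
The multigraph remains connected, with even degrees. Cases (iii) and (iv) cost
at most $\kappa+2$ times the total price of the damaged links. So we have a
certificate of cost $\OPT+O(\eps W)$. Its size is polynomial in $n/\eps$.

\paragraph{The width.}
We map the graph of the certificate into $G_X$ as in
Lemma~\ref{lem:congestion}.
\begin{itemize}\itemsep 0pt
\item A vertex of $M$ that comes from $G_X$ is mapped to itself.
\item A region $R_i$ is mapped to the part of $\Omega$ from $v_i$ to the corner
of the next region, or to $v_i$ if it is the last region. In case (i) we add the
edges of its link, and the cycles representing the vertices of the link other
than the contact. As the link is intact, each of these cycles stands for a
single vertex of $G$, which lies on no other link.
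\item A cell paid for a bundle is mapped to the part of $\Omega$ between the
corners of the first and the last region of the bundle.
\item A new vertex from case (iv) is mapped to the part of $\Omega$ between
$v_i$ and the corner of the region of its parent. If the parent is intact, we
add the image of that region.
\end{itemize}
All images are connected, and adjacent vertices have intersecting or adjacent
images.

Between the first and the last corner of a bundle, $\Omega$ runs along the range
of the bundle on its first edge, and around the branches of $T$ attached inside
this range. These branches contain no cell edge of $T_0$. By
Lemma~\ref{lem:bundles}, each position on $\Omega$ is therefore used by $O(K^2)$
bundles, and it is used $O(1)$ times by each. Since $\Omega$ visits every vertex
at most twice, each vertex of $G_X$ lies in $O(K^2)$ images. By
Lemma~\ref{lem:congestion}, the width is $O_\eps(1)$.

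This proves Lemma~\ref{lem:structure}. Applying Lemma~\ref{lem:dp} for every
shift and returning the shortest tour found proves Theorem~\ref{thm:improve}.
\qed

\begin{thebibliography}{99}\itemsep 1pt

\bibitem{AH94}
E.~M. Arkin and R.~Hassin,
Approximation algorithms for the geometric covering salesman problem,
\emph{Discrete Appl. Math.} \textbf{55} (1994), 197--218.

\bibitem{Ar98}
S.~Arora,
Polynomial time approximation schemes for Euclidean traveling salesman and other
geometric problems,
\emph{J. ACM} \textbf{45} (1998), 753--782.

\bibitem{Ba94}
B.~S. Baker,
Approximation algorithms for NP-complete problems on planar graphs,
\emph{J. ACM} \textbf{41} (1994), 153--180.

\bibitem{BDHM16}
M.~Bateni, E.~D. Demaine, M.~Hajiaghayi, and D.~Marx,
A PTAS for planar group Steiner tree via spanner bootstrapping and prize
collecting, in \emph{Proc. 48th ACM Symposium on Theory of Computing}, 2016.

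\bibitem{CJ18}
T.-H.~H. Chan and S.~H.-C. Jiang,
Reducing curse of dimensionality: improved PTAS for TSP (with neighborhoods) in
doubling metrics, \emph{ACM Trans. Algorithms} \textbf{14} (2018).

\bibitem{CS89}
K.~L. Clarkson and P.~W. Shor,
Applications of random sampling in computational geometry, II,
\emph{Discrete Comput. Geom.} \textbf{4} (1989), 387--421.

\bibitem{DT14}
A.~Dumitrescu and C.~D. T\'oth,
On the total perimeter of homothetic convex bodies in a convex container,
arXiv:1405.3950, 2014.

\bibitem{DT15}
A.~Dumitrescu and C.~D. T\'oth,
Constant-factor approximation for TSP with disks, arXiv:1506.07903, 2015.

\bibitem{EFS09}
K.~Elbassioni, A.~V. Fishkin, and R.~Sitters,
Approximation algorithms for the Euclidean traveling salesman problem with
discrete and continuous neighborhoods,
\emph{Internat. J. Comput. Geom. Appl.} \textbf{19} (2009), 173--193.

\bibitem{GS25}
B.~Ghaseminia and M.~R. Salavatipour,
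A PTAS for TSP with neighbourhoods over parallel line segments,
in \emph{Proc. 41st Symposium on Computational Geometry}, 2025; arXiv:2504.02190.

\bibitem{Kl08}
P.~N. Klein,
A linear-time approximation scheme for TSP in undirected planar graphs with
edge-weights, \emph{SIAM J. Comput.} \textbf{37} (2008), 1926--1952.

\bibitem{KM14}
P.~N. Klein and D.~Marx,
A subexponential parameterized algorithm for Subset TSP on planar graphs,
in \emph{Proc. 25th ACM-SIAM Symposium on Discrete Algorithms}, 2014.

\bibitem{MM95}
C.~Mata and J.~S.~B. Mitchell,
Approximation algorithms for geometric tour and network design problems,
in \emph{Proc. 11th ACM Symposium on Computational Geometry}, 1995, pp.~360--369.

\bibitem{Mi99}
J.~S.~B. Mitchell,
Guillotine subdivisions approximate polygonal subdivisions: a simple
polynomial-time approximation scheme for geometric TSP, $k$-MST, and related
problems, \emph{SIAM J. Comput.} \textbf{28} (1999), 1298--1309.

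\bibitem{Mi07}
J.~S.~B. Mitchell,
A PTAS for TSP with neighborhoods among fat regions in the plane,
in \emph{Proc. 18th ACM-SIAM Symposium on Discrete Algorithms}, 2007;
revised version, arXiv:1703.01646.

\bibitem{Mi10}
J.~S.~B. Mitchell,
A constant-factor approximation algorithm for TSP with pairwise-disjoint
connected neighborhoods in the plane,
in \emph{Proc. 26th ACM Symposium on Computational Geometry}, 2010, pp.~183--191.

\bibitem{Ru95}
J.~Ruppert,
A Delaunay refinement algorithm for quality 2-dimensional mesh generation,
\emph{J. Algorithms} \textbf{18} (1995), 548--585.

\bibitem{Sa72}
N.~Sauer,
On the density of families of sets,
\emph{J. Combin. Theory Ser. A} \textbf{13} (1972), 145--147.

\bibitem{Sp13}
S.~Spirkl,
The guillotine approach for TSP with neighborhoods revisited,
arXiv:1312.0378, 2013.

\bibitem{Va10}
K.~Varadarajan,
Weighted geometric set cover via quasi-uniform sampling,
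in \emph{Proc. 42nd ACM Symposium on Theory of Computing}, 2010.

\end{thebibliography}
\end{document}
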